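\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amssymb,mathtools,mathrsfs,fullpage,hyperref}
\usepackage{tikz-cd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\Lot}{\otimes^{\mathbb{L}}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
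\newcommand{\diag}{\operatorname{diag}}

\numberwithin{equation}{section}

\begin{document}

\title{Algebraic K-Theory of Smoothing Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We compute the algebraic K-theory of the algebra $\cK$ of smoothing operators on a closed manifold. It is $\C/\Z$ in every odd positive degree and zero in every even positive degree. More generally, for any Fr\'echet algebra $L$, we show that the difference between the algebraic and topological K-theory of $\cK\hot L$ is cyclic homology. If $L$ is unital and nuclear, it is the continuous cyclic homology of $L$. This settles the comparison problem of Karoubi for stabilization by smoothing operators, a case outside the scope of the theorems of Suslin-Wodzicki and Corti\~nas-Thom. The proof uses factorization of Dixmier-Malliavin type and excision for ideals of flat functions.
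\end{abstract}

\section{Introduction}

Let $\cK$ denote the algebra of complex matrices $(a_{ij})_{i,j\in\N}$ whose entries decrease faster than every power of $i+j$. Expansion in eigenfunctions of a Laplacian identifies $\cK$ with the algebra of smoothing operators on any closed manifold $M$ of positive dimension. Equivalently, $\cK$ is the smooth convolution algebra of the pair groupoid $M\times M$. By a \emph{Fr\'echet algebra} we mean a complex Fr\'echet space with a continuous associative product. Neither a unit nor submultiplicative seminorms are required. For such an algebra $L$, we write $\cK(L)=\cK\hot L$ for the algebra of rapidly decreasing matrices over $L$.

Karoubi \cite{Karoubi1} raised the problem of comparing the algebraic and topological K-theory of algebras stabilized by operators. For the C*-algebra $\mathbb{K}$ of all compact operators he conjectured that the two agree. This was the first major application of H-unitality.

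\begin{thm}[Suslin-Wodzicki, \cite{SW}]
For every C*-algebra $B$, the algebraic and topological K-groups of $B\otimes\mathbb{K}$ coincide in all degrees.
\end{thm}

Smaller algebras of operators carry traces and determinants, and for them the two theories differ. Following results announced by Wodzicki \cite{Wodzicki2}, Corti\~nas and Thom identified the difference. Below, $HC$ denotes cyclic homology formed with algebraic tensor products over $\Q$.

\begin{thm}[Corti\~nas-Thom, \cite{CT}]\label{CT}
Let $L$ be a locally convex algebra and $J$ a proper Fr\'echet ideal of bounded operators on a separable Hilbert space. Then there is a long exact sequence
\[ \cdots\to \Ktop_{n+1}(L\hot J)\to HC_{n-1}(L\hot J)\to K_n(L\hot J)\to \Ktop_n(L\hot J)\to\cdots. \]
\end{thm}

They also treat algebraic tensor products with the more general ``sub-harmonic'' ideals, such as the Schatten ideals $\mathcal{L}^p$ for $p>0$. Their arguments rest on a homotopy invariance theorem which descends from work of Kasparov, Higson \cite{Higson} and Cuntz-Thom \cite{CuntzThom}. That theorem needs the ideal to contain an operator whose singular values decay only like a power of $n$. No smoothing operator has this property. The algebra $\cK$ is therefore left out, although it is the stabilization used in the topological K-theory of Fr\'echet algebras \cite{Phillips}, \cite{Cuntz}. To our knowledge, the group $K_n(\cK)$ has not been determined for any $n\geq2$.

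The aim of this article is to solve the comparison problem for $\cK$. The groups $\Ktop_n(L)$ below are defined in Section~5. They are those of Phillips and Cuntz when $L$ has submultiplicative seminorms.

\begin{thm}\label{main1}
For any Fr\'echet algebra $L$, there is a natural long exact sequence, indexed by $n\in\Z$,
\[ \cdots\to \Ktop_{n+1}(L)\to HC_{n-1}(\cK(L))\to K_n(\cK(L))\to \Ktop_n(L)\to\cdots. \]
\end{thm}

The algebraic cyclic homology of a topological algebra is usually inaccessible. Here it can be computed. Write $HC^{\cont}_*(L)$ for the cyclic homology formed with completed projective tensor products over $\C$.

\begin{thm}\label{main2}
For any unital, nuclear Fr\'echet algebra $L$, the generalized trace is an isomorphism $HC_*(\cK(L))\to HC_*^{\cont}(L)$. Consequently, there is a natural long exact sequence
\[ \cdots\to \Ktop_{n+1}(L)\to HC^{\cont}_{n-1}(L)\to K_n(\cK(L))\to \Ktop_n(L)\to\cdots. \]
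\end{thm}

Taking $L=\C$ gives the K-theory of smoothing operators.

\begin{cor}\label{main3}
For $n\geq1$, we have $K_n(\cK)\cong\C/\Z$ if $n$ is odd and $K_n(\cK)=0$ if $n$ is even. For $n\leq0$, we have $K_n(\cK)\cong\Z$ if $n$ is even and $K_n(\cK)=0$ if $n$ is odd.
\end{cor}

The new content of the corollary lies in degrees $n\geq2$. Theorem~\ref{main2} also applies to $C^\infty(M)$, to smooth noncommutative tori and to algebras of holomorphic functions.

\begin{rmk}
The sequence in Theorem~\ref{main2} has the form of the one satisfied by Karoubi's multiplicative K-theory \cite{Karoubi2}, the natural target of regulators such as the Connes-Karoubi character \cite{CK}. Clausen and Scholze have proposed, in lectures, a similar description of the K-theory of nuclear modules on a complex manifold in terms of Deligne cohomology. We do not compare their categories with the algebras considered here.
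\end{rmk}

Our starting point is the method by which Francis \cite{Francis}, building on Dixmier-Malliavin \cite{DM}, proved H-unitality for smooth groupoid algebras and their infinite order vanishing ideals. Recall that an algebra is \emph{H-unital} if its bar complex is acyclic. A chain involves only finitely many elements. One can therefore choose a common factor after these elements are given, and use division by that factor as a linear map on a submodule containing them. The resulting maps are fed into the following criterion.

\begin{propn}[4.1 Proposition, \cite{Wodzicki1}]\label{criterion}
Let $A$ be an algebra over a field. Suppose that each finite subset of $A$ lies in a right ideal $A_0$ admitting a right $A$-linear map $A_0\to A\otimes A$ whose composition with the product is the inclusion. Then $A$ is H-unital.
\end{propn}

\begin{ex}\label{Hunital}
Let $L$ be a unital Fr\'echet algebra and $A=\cK(L)$. Given a finite subset of $A$, Lemma~\ref{division} below provides a positive diagonal matrix $\lambda\in\cK$ such that the right ideal $\lambda A$ contains it. The map $a\mapsto\lambda\otimes\lambda^{-1}a$ on $\lambda A$ is right $A$-linear. Thus $A$ is H-unital over $\Q$.
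\end{ex}

We use both parts of this method. Division by a rapidly decreasing function allows an infinite sum of tensors to be stored as a single tensor, and this leads to Theorem~\ref{main2}. Excision for the ideal of functions flat along a closed set, with quotient an algebra of Whitney jets, leads to Theorem~\ref{main1}. Flat functions on the diagonal of $\R^2$ are what make a subdivision argument converge in $\cK$.

The article is organized as follows. Section~2 fixes conventions and recalls the results we quote. Section~3 contains the factorization lemmas. Section~4 shows that, after stabilization, infinitesimal K-theory does not see formal power series variables. Section~5 proves Theorem~\ref{main1}. Section~6 carries out two homological computations over an auxiliary crossed product. Section~7 deduces Theorem~\ref{main2} and Corollary~\ref{main3}.

\section{Homology theories for nonunital algebras}

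Algebras are over $\Q$, and an undecorated $\otimes$ is the algebraic tensor product over $\Q$. We write $K$ for nonconnective algebraic K-theory and $HH$, $HC$, $HC^-$, $HP$ for the Hochschild and cyclic theories over $\Q$, all regarded as spectra. Each of these theories $E$ is extended to nonunital algebras by letting $E(A)$ be the fiber of $E(A^+)\to E(\Q)$, where $A^+=\Q\oplus A$. There are natural fiber sequences
\begin{equation}\label{fibers}
\Sigma HC\to HC^-\to HP,\qquad\qquad \Kinf\to K\to HC^-.
\end{equation}
The second one defines \emph{infinitesimal K-theory} as the fiber of the Chern character.

For an $A$-bimodule $M$, we write $H_*(A,M)$ for the homology of the Hochschild complex $C_n(A,M)=M\otimes A^{\otimes n}$. It equals $H_*(A^+,M)$. If $A$ is H-unital, then $HH_*(A)=H_*(A,A)$, the product $A\Lot_{A^+}A\to A$ is a quasi-isomorphism, and $A$ satisfies excision in $HH$ \cite{Wodzicki1}. For every $A$, the groups $HC_*(A)$ are computed by the Connes complex, whose term of degree $n\geq0$ is the space of cyclic coinvariants of $A^{\otimes(n+1)}$. See \cite{Loday} for these matters.

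\begin{thm}[\cite{Goodwillie1}, \cite{Goodwillie2}, \cite{CQ}, \cite{Cortinas}]\label{excision}
Let $E$ be $\Kinf$ or $HP$.
\begin{enumerate}
\item $E$ vanishes on nilpotent algebras.
\item $E$ sends every short exact sequence of algebras to a fiber sequence.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Carlsson}, \cite{KW}]\label{carlsson}
For any sequence of small additive categories $\mathcal{A}_m$, the map $K(\prod_m\mathcal{A}_m)\to\prod_mK(\mathcal{A}_m)$ is an equivalence.
\end{thm}

Let $M_\infty A$ be the algebra of finitely supported matrices over $A$. For unital $A$ and $n\leq\infty$, the corner embedding $A\to M_nA$ induces an equivalence in all of the above theories. By excision, the same holds for arbitrary $A$ if $E$ is $\Kinf$ or $HP$. These two theories also preserve finite products. Hence, if $f,g:B\to A$ are homomorphisms whose images annihilate each other, then $(f+g)_*=f_*+g_*$.

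Now let $I$ be one of the sets $\N^d$ or $\Z^d$ with $d\geq1$, and let $V$ be a Fr\'echet space. A function $I\to V$ is \textbf{rapid} if each continuous seminorm of it decreases faster than every power of $|i|$. It is \textbf{tempered} if each continuous seminorm of it has polynomial growth. We write $\cS(I,V)$ for the Fr\'echet space of rapid functions and put $\cK_I(V)=\cS(I\times I,V)$. An injection $\iota:I\to I'$ is \textbf{admissible} if each of $2+|i|$ and $2+|\iota(i)|$ is bounded by a power of the other. Any two of our index sets are related by an admissible bijection, so $\cK_I(L)\cong\cK(L)$.

\begin{lemma}\label{stable}
Let $L$ be a Fr\'echet algebra and let $E$ be $\Kinf$ or $HP$. The embeddings $\cK_I(L)\to\cK_{I'}(L)$ given by admissible injections all induce the same isomorphism on $E_*$. In particular, if $A=\cK(L)$, the corner embedding $A\to\cK(A)$ induces an isomorphism. If $L$ is unital, the same is true for $E=HH$.
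\end{lemma}
\begin{proof}
It is enough to show that an admissible injection $I\to I$ induces the identity. Its matrix $v$ and the transpose $w$ are multipliers of $A=\cK_I(L)$, with $wv=1$. The endomorphism $x\mapsto\diag(v,1)\,x\,\diag(w,1)$ of $M_2A$ fixes the second corner, so it induces the identity on $E_*(M_2A)$. On the first corner it is the embedding $a\mapsto vaw$, which must then induce the identity on $E_*(A)$. For $HH$, the corner embeddings are equivalences by excision, since $A$ and $M_2A$ are H-unital by Example~\ref{Hunital}.
\end{proof}

\section{Factorization of rapidly decreasing functions}

The first lemma is an elementary counterpart, for sequences, of the factorization of flat functions in Section~6 of \cite{Francis}. By a \textbf{weight} we mean a rapid function $I\to(0,\infty)$.

\begin{lemma}\label{division}
Given finitely many rapid functions $x$ on $I$ with values in Fr\'echet spaces, there is a weight $\lambda$ such that all the quotients $x/\lambda$ are rapid.
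\end{lemma}
\begin{proof}
Apply a defining sequence of seminorms to each function, and list the resulting rapid scalar functions as $f_1,f_2,\ldots$. Choose $c_k>0$ with $c_kf_k(i)\leq2^{-k}(1+|i|)^{-k}$ for all $i$. Then $f(i)=e^{-|i|}+\sum_kc_kf_k(i)$ is a weight. So is $\lambda=f^{1/2}$, and $f_k/\lambda\leq\lambda/c_k$.
\end{proof}

Next we introduce coordinates adapted to a finite set of rapid functions. Call a Fr\'echet space \textbf{standard} if it is $\cS(\N,\C)$ or $\C^n$, and denote its unit vectors by $e_j$.

\begin{lemma}\label{coordinates}
Let $W$ be a Fr\'echet space. For every finite subset $\mathscr{P}\subseteq\cS(I,W)$, there is a continuous linear injection $U\to W$, with $U$ standard, such that $\mathscr{P}\subseteq\cS(I,U)$. Moreover, $V\hot U\to V\hot W$ is injective for every Fr\'echet space $V$.
\end{lemma}
\begin{proof}
By interlacing the members of $\mathscr{P}$, we may assume that there is a single one, $x$. Lemma~\ref{division} gives a weight $\lambda$ with $x/\lambda^2$ rapid. Define a continuous map $T:\ell^2(I)\to W$ by $T\delta_i=x(i)/\lambda(i)^2$, and let $P$ be the orthogonal projection onto $(\ker T)^\perp$. The nonzero singular values $s_j$ of the operator $P\lambda$ decrease rapidly. Let $u_j\in(\ker T)^\perp$ be the corresponding orthonormal left singular vectors. Then $P\lambda\delta_i=\sum_js_jt_{ij}u_j$ with $|t_{ij}|\leq1$, and so
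\[ x(i)=\lambda(i)\,T(P\lambda\delta_i)=\sum_j\lambda(i)s_jt_{ij}\,Tu_j. \]
Let $U$ be the standard space indexed by the $j$'s. The map $e_j\mapsto Tu_j$ is a continuous injection $U\to W$, and the formula shows that $x\in\cS(I,U)$.

An element of $V\hot U$ is a rapid (or finite) sequence $z$ in $V$. Suppose that it maps to zero in $V\hot W$. For each continuous functional $\ell$ on $V$, the element $\ell(z)\in U$ then maps to zero in $W$, so $\ell(z)=0$. Hence $z=0$.
\end{proof}

The last lemma goes back to Grothendieck. It is the only place where nuclearity of the coefficients is used.

\begin{lemma}\label{nuclear}
Let $V$ and $W$ be Fr\'echet spaces with $W$ nuclear. Every $u\in V\hot W$ has the form $\sum_jv_j\otimes w_j$, where $(v_j)$ and $(w_j)$ are rapid.
\end{lemma}
\begin{proof}
Write $u=\sum_nc_nv_n'\otimes w_n'$ with $c\in\ell^1$ and $(v'_n)$, $(w_n')$ bounded (\cite{Treves}, Theorem~45.1). Let $p_1,p_2,\ldots$ be Hilbert seminorms defining the topology of $W$. For sufficiently small $\varepsilon_k>0$, the vectors $w_n'$ lie in the unit ball of the Hilbert space $H=\{w\in W:\sum_k\varepsilon_kp_k(w)^2<\infty\}$. By nuclearity, the map from $H$ to the completion of $(W,p_k)$ factors through arbitrarily many Hilbert-Schmidt operators. Its singular values $s^{(k)}_1,s^{(k)}_2,\ldots$ therefore decrease rapidly.

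Let $H_n\subseteq H$ be spanned by the first $n$ right singular vectors of each of the first $n$ of these maps. The $H_n$ increase, their union is dense, and $\dim H_n\leq n^2$. Choose an orthonormal basis $(w_j)$ of $H$ adapted to this flag. If $n\geq k$ and $j>n^2$, then $w_j\perp H_n$, so $p_k(w_j)\leq s^{(k)}_{n+1}$. Thus $(w_j)$ is rapid in $W$. Now $u=\sum_jv_j\otimes w_j$, where $v_j=\sum_nc_n\langle w'_n,w_j\rangle v_n'$ is bounded. By Lemma~\ref{division}, a weight can be moved from $w_j$ to $v_j$.
\end{proof}

\section{Infinite products and formal power series}

Throughout this section and the next, $E$ denotes $\Kinf$ or $HP$. We show that, for stable Fr\'echet algebras, the nilinvariance of $E$ extends to ideals of formal power series. The idea of combining infinite matrices with Theorem~\ref{carlsson} in order to pass to a limit is modelled on Efimov's continuity theorem \cite{Efimov}. Compatibility of topological Hochschild homology with products was studied in \cite{Cordova}.

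\begin{lemma}\label{products}
For any algebras $R_1,R_2,\ldots$, the map $E(\prod_mM_\infty R_m)\to\prod_mE(M_\infty R_m)$ is an equivalence.
\end{lemma}
\begin{proof}
By excision for the sequences $0\to R_m\to R_m^+\to\Q\to0$, we may assume that the $R_m$ are unital. Then $P=\prod_mM_\infty R_m$ is the directed union of its unital corners $\prod_mM_{N_m}R_m$. These are the endomorphism rings of the objects of $\prod_m\mathcal{A}_m$, where $\mathcal{A}_m$ is the category of finitely generated free $R_m$-modules. So $K(P)\simeq K(\prod_m\mathcal{A}_m)$, and Theorem~\ref{carlsson} gives the analogue of the lemma for $K$.

For any algebra $B$, put $B[\epsilon]=B\otimes\Q[\epsilon]/(\epsilon^2)$. By Theorem~\ref{excision} and \eqref{fibers}, there is a natural isomorphism
\[ \ker\big(K_{n+1}(B[\epsilon])\to K_{n+1}(B)\big)\cong\ker\big(HC_n(B[\epsilon])\to HC_n(B)\big). \]
The Connes complex of $B[\epsilon]$ is graded by the number of occurrences of $\epsilon$, and its part of weight one is $C_*(B,B)$. Thus $H_n(B,B)$ is a natural retract of $K_{n+1}(B[\epsilon])$. Since $P[\epsilon]=\prod_mM_\infty(R_m[\epsilon])$, the analogue of the lemma holds for the functor $B\mapsto H_n(B,B)$. The algebras $P$ and $M_\infty R_m$ have local units, so this is the analogue for $HH$.

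The analogue for $HC$ follows by induction on the degree from the Connes periodicity sequence. The analogue for $HC^-=HH^{hS^1}$ follows because homotopy limits commute with products. Now apply \eqref{fibers}.
\end{proof}

\begin{propn}\label{formal}
Let $B=\cK(L)$ for a Fr\'echet algebra $L$, and let $\fm$ be the ideal of series without constant term in $B[[t_1,\ldots,t_r]]$. Then $E(\fm)=0$.
\end{propn}
\begin{proof}
With the topology of coefficientwise convergence, $\fm$ is $\cK$ of the corresponding ideal in $L[[t_1,\ldots,t_r]]$. By Lemma~\ref{stable}, it suffices to show that the corner embedding $\fm\to\cK(\fm)$ is zero on $E_n$.

For $k\geq1$, let $\fm_k\subseteq\fm$ consist of the series of order at least $k$. The quotient $\fm/\fm_k$ is nilpotent, so $E_n(M_\infty\fm_k)\cong E_n(\fm_k)\cong E_n(\fm)$. Given $x\in E_n(\fm)$, let $x_k\in E_n(M_\infty\fm_k)$ correspond to it. Put
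\[ P=\prod_{k\geq1}M_\infty\fm_k,\qquad\qquad P'=\prod_{k\geq1}M_\infty\fm_{k+1}. \]
By Lemma~\ref{products}, the sequences $(x_k)$ and $(x_{k+1})$ determine classes $X\in E_n(P)$ and $X'\in E_n(P')$. Let $j:P'\to P$ be the factorwise inclusion, and let $j':P'\to P$ identify $P'$ with the product of the factors with $k\geq2$. Comparing components and using Lemma~\ref{products} again, we have
\begin{equation}\label{swindle}
j_*X'=X=x_1+j'_*X'.
\end{equation}

Each continuous seminorm on $\fm$ vanishes on $\fm_k$ for all large $k$. Hence forming block diagonal matrices defines a homomorphism $\Delta:P\to\cK_{\N^2}(\fm)$, where the $k$th block occupies the indices $(k,l)$, $l\in\N$. The maps $\Delta j$ and $\Delta j'$ differ by the admissible injection $(k,l)\mapsto(k+1,l)$, so they agree on $E_n$. Applying $\Delta_*$ to \eqref{swindle} gives $\Delta_*x_1=0$. This class is the image of $x$ under a corner embedding.
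\end{proof}

\section{Comparison with topological K-theory}

In this section we prove Theorem~\ref{main1}. The essential step is the following invariance theorem.

\begin{thm}\label{invariance}
Let $A=\cK(L)$ for a Fr\'echet algebra $L$. The evaluations $\ev_0,\ev_1:C^\infty(\R,A)\to A$ induce the same map on $E_*$.
\end{thm}
\begin{proof}
For $r=0,1,2$, let $C_r=C^\infty(\R^{r+1},A)$, with coordinates $s_0,\ldots,s_r$. For $r=1,2$, let $J_r\subseteq C_r$ be the ideal of functions vanishing to infinite order on the diagonal $s_0=\cdots=s_r$. Borel's lemma holds for functions with values in a Fr\'echet space, by the usual choice of rapidly shrinking cutoffs. So Taylor expansion in the variables $t_i=s_i-s_0$ gives an exact sequence
\[ 0\to J_r\to C_r\to C_0[[t_1,\ldots,t_r]]\to0. \]
Since $C_0=\cK(C^\infty(\R,L))$, Proposition~\ref{formal} shows that $E(C_0[[t_1,\ldots,t_r]])\simeq E(C_0)$. Restriction to the diagonal, $C_r\to C_0$, has a multiplicative section. Excision therefore gives short exact sequences
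\begin{equation}\label{flatseq}
0\to E_n(J_r)\to E_n(C_r)\to E_n(C_0)\to0.
\end{equation}

Let $x\in E_n(C_0)$. Write $p_a^*$ and $p_{ab}^*$ for the maps on $E_n$ induced by pullback along coordinate projections. By \eqref{flatseq}, there is a unique $\delta\in E_n(J_1)$ whose image in $E_n(C_1)$ is $p_1^*x-p_0^*x$. Pullback along $p_{ab}$ maps $J_1$ into $J_2$, and
\begin{equation}\label{cocycle}
p_{02}^*\delta=p_{01}^*\delta+p_{12}^*\delta\qquad\text{in }E_n(J_2).
\end{equation}
Indeed, this identity holds in $E_n(C_2)$, into which $E_n(J_2)$ injects.

Enumerate the dyadic subintervals $[a_k,b_k]$ of $[0,1]$ by the integers $k\geq1$, so that $[a_1,b_1]=[0,1]$ and the left and right halves of the $k$th interval have indices $2k$ and $2k+1$. Let $c_k$ be the midpoint of the $k$th interval. We have $b_k-a_k\leq2/k$. By flatness, the formulas
\[ \Phi(f)=\diag\big(f(a_k,c_k,b_k)\big)_{k\geq1},\qquad\Psi(g)=\diag\big(g(a_k,b_k)\big)_{k\geq1} \]
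define homomorphisms $\Phi:J_2\to\cK(A)$ and $\Psi:J_1\to\cK(A)$. Split $\Psi$ into three orthogonal pieces $\Psi^1$, $\Psi^{\mathrm{even}}$ and $\Psi^{\mathrm{odd}}$, consisting of the entries with $k=1$, with $k$ even and with $k\geq3$ odd.

The composition of $\Phi$ with pullback along $p_{02}$ is $\Psi$. Its compositions with pullback along $p_{01}$ and $p_{12}$ become $\Psi^{\mathrm{even}}$ and $\Psi^{\mathrm{odd}}$ after the admissible injections $k\mapsto2k$ and $k\mapsto2k+1$. Applying $\Phi_*$ to \eqref{cocycle} and using Lemma~\ref{stable}, we obtain
\[ \Psi^1_*\delta+\Psi^{\mathrm{even}}_*\delta+\Psi^{\mathrm{odd}}_*\delta=\Psi^{\mathrm{even}}_*\delta+\Psi^{\mathrm{odd}}_*\delta. \]
Thus $\Psi^1_*\delta=0$. But $\Psi^1_*\delta$ is the image of $(\ev_1)_*x-(\ev_0)_*x$ under the corner isomorphism $E_n(A)\to E_n(\cK(A))$.
\end{proof}

In other words, $L\mapsto E_*(\cK(L))$ is invariant under smooth homotopies. From here we follow the strategy of \cite{CT}.

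\begin{defn}
Let $\Delta^p=\{t\in\R^{p+1}:\sum t_i=1\}$. For a Fr\'echet algebra $L$, put $A=\cK(L)$ and consider the simplicial algebra $A_p=C^\infty(\Delta^p,A)$. We define $\Ktop(L)$ to be the geometric realization $|K(A_\bullet)|$.
\end{defn}

\begin{thm}\label{square}
For any Fr\'echet algebra $L$, there is a natural homotopy cartesian square
\[ \begin{tikzcd}
K(\cK(L))\ar[r]\ar[d] & \Ktop(L)\ar[d]\\
HC^-(\cK(L))\ar[r] & HP(\cK(L)).
\end{tikzcd} \]
\end{thm}
\begin{proof}
Each $\Delta^p$ is smoothly contractible, so Theorem~\ref{invariance} shows that $E(A)\to E(A_p)$ is an equivalence for all $p$. Hence $|E(A_\bullet)|\simeq E(A)$ for $E=\Kinf$ and $E=HP$.

The simplicial vector space $A_\bullet$ is a module over the simplicial ring of rational polynomials on $\Delta^\bullet$. In $\pi_0$ of this ring we have $1=0$, as the coordinate function on $\Delta^1$ shows. So $A_\bullet$ is acyclic. By the K\"unneth theorem, its tensor powers are acyclic, and so are their cyclic coinvariants, since we work over $\Q$. Thus $|HC(A_\bullet)|=0$.

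Realization preserves the fiber sequences \eqref{fibers}. The first gives $|HC^-(A_\bullet)|\simeq HP(A)$. The second then becomes a fiber sequence
\begin{equation}\label{topfiber}
\Kinf(A)\to\Ktop(L)\to HP(A).
\end{equation}
It receives a map from $\Kinf(A)\to K(A)\to HC^-(A)$ which is the identity on fibers. This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By Theorem~\ref{square} and \eqref{fibers}, the fiber of $K(\cK(L))\to\Ktop(L)$ is $\Sigma HC(\cK(L))$. Take homotopy groups.
\end{proof}

It remains to justify the notation $\Ktop$. Let $SL$ be the algebra of smooth functions $[0,1]\to L$ vanishing at both endpoints.

\begin{cor}\label{topological}
The functor $\Ktop$ is invariant under smooth homotopies and under $L\to\cK(L)$, and it sends extensions of Fr\'echet algebras to fiber sequences. Moreover,
\[ \Ktop_n(L)\cong K_n(\cK(L))\quad(n\leq0),\qquad\qquad\Ktop_n(L)\cong K_0(\cK(S^nL))\quad(n\geq0). \]
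\end{cor}
\begin{proof}
The functor $L\mapsto\cK(L)$ preserves extensions of Fr\'echet algebras. So the outer terms of \eqref{topfiber} have the three stated properties, and therefore so does the middle one. The first isomorphism follows from Theorem~\ref{main1}, because $HC$ vanishes in negative degrees. The algebra of smooth functions $[0,1]\to L$ vanishing at $0$ is smoothly contractible and is an extension of $L$ by $SL$. Hence $\Ktop_n(L)\cong\Ktop_{n-1}(SL)$, which gives the second isomorphism.
\end{proof}

The three properties in the corollary imply Bott periodicity, by Cuntz's argument with the smooth Toeplitz extension \cite{Cuntz}. If $L$ has submultiplicative seminorms, then $K_0(\cK(L))$ is the topological $K_0$ of \cite{Phillips} and \cite{Cuntz}, so $\Ktop_*$ is their theory.

\section{Homology over an auxiliary crossed product}

To compute the Hochschild homology of $\cK(L)$, we compare it with that of a simpler algebra of multipliers. Let $G=\bigcup_d\Z^d$ be the free abelian group of countably infinite rank. Let $R=\ell^\infty(G)$ be the algebra of bounded complex functions on $G$, and let $F=R\rtimes G$ be the algebraic crossed product. For a Fr\'echet space $V$, extension by zero allows us to form
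\[ \cS(G,V)=\bigcup_d\cS(\Z^d,V),\qquad\qquad\cK_G(V)=\bigcup_d\cK_{\Z^d}(V). \]
The algebra $F$ acts by multiplications and translations. This makes $\cS(G,V)$ a left or right $F$-module, according to whether we think of columns or rows, and it makes $\cK_G(V)$ an $F$-bimodule.

\subsection{Group homology}

Each $G$-module $N$ considered below is an increasing union of $\Z^d$-submodules $N_d$, consisting of the elements supported on $\Z^d$. Thus
\[ H_*(G,N)=\varinjlim_dH_*(\Z^d,N_d). \]
We write $[z]$ for the image in $H_*(G,N)$ of a class $z\in H_*(\Z^d,N_{d'})$, where $d'\geq d$. When $d$ is fixed, we write points of $\Z^{d+1}$ as pairs $(g,j)$ and let $\sigma$ be the translation $(g,j)\mapsto(g,j+1)$. An abelian group acts trivially on its homology with any coefficients, so
\begin{equation}\label{shift}
[\sigma z]=[z].
\end{equation}
The extra coordinate $j$ will be used to store the terms of an infinite sum.

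\begin{lemma}\label{summation}
Summation identifies $H_0(\Z^d,\cS(\Z^d,V))$ with $V$, and the higher homology groups vanish. The same is true of $H_*(G,\cS(G,V))$.
\end{lemma}
\begin{proof}
The sequence $0\to\cS(\Z,V)\xrightarrow{1-\sigma}\cS(\Z,V)\to V\to0$ is exact, because the partial sums of a rapid function with total sum zero form a rapid function. Apply this one coordinate at a time, and then pass to the limit.
\end{proof}

\subsection{Tensor products}

\begin{propn}\label{tensor}
Let $V$ and $W$ be Fr\'echet spaces with $W$ nuclear. The map $y\otimes x\mapsto\sum_gy(g)\otimes x(g)$ is a quasi-isomorphism
\[ \cS(G,V)\Lot_F\cS(G,W)\to V\hot W. \]
\end{propn}
\begin{proof}
Put $Y=\cS(G,V)$ and $X=\cS(G,W)$. We first check that $Y$ is flat over $R$. Suppose that $fy=0$ for a row $f\in R^n$ and a column $y\in Y^n$. The orthogonal projections onto the kernels of the $f(g)$ form a matrix $p\in M_n(R)$ with $fp=0$ and $py=y$. So the equational criterion for flatness is satisfied. Consequently, the homology of $Y\Lot_FX$ is $H_*(G,N)$, where $N=Y\otimes_RX$.

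Let $y$ and $x$ be functions on $\Z^d$ with values in $V$ and $W$. If $y$ is tempered and $x$ is rapid, use Lemma~\ref{division} to choose a weight $\lambda$ with $x/\lambda$ rapid, and put
\[ \langle y,x\rangle=\lambda y\otimes\lambda^{-1}x\in N_d. \]
This does not depend on $\lambda$. Indeed, we can compare any two choices with their sum, and if $\lambda\leq\lambda'$ then $\lambda/\lambda'\in R$ can be moved across the tensor sign. We define $\langle y,x\rangle$ symmetrically when $y$ is rapid and $x$ is tempered. These symbols are biadditive, $R$-balanced and compatible with translations, and they equal $y\otimes x$ when both entries are rapid. If $y$ and $x$ are tempered and $f$ is a rapid scalar function, then
\begin{equation}\label{move}
\langle y,fx\rangle=\langle fy,x\rangle.
\end{equation}
To see this, write $f=\lambda^2u$ with $\lambda$ a weight and $u$ rapid. Both sides equal $\lambda uy\otimes\lambda x$.

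Suppose first that $W$ is standard. Write $x(g)=\sum_lx_l(g)e_l$, and likewise $z(g)=\sum_lz_l(g)\otimes e_l$ for $z\in Z_d\coloneqq\cS(\Z^d,V\hot W)$. Let $\mu:N_d\to Z_d$ be the pointwise tensor product. Define $\Z^d$-equivariant maps $s:Z_d\to N_{d+1}$ and $h,h':N_d\to N_{d+1}$ by
\begin{align*}
s(z)&=\big\langle z_j(g),\,e_j\big\rangle,\\
h(y\otimes x)&=\Big\langle y(g),\,\sum_{l\geq j}x_l(g)e_l\Big\rangle,\qquad
h'(y\otimes x)=\Big\langle y(g),\,\sum_{l>j}x_l(g)e_l\Big\rangle.
\end{align*}
Here the entries are functions of $(g,j)$ for $j\geq0$, extended by zero, and $e_j=0$ if $j$ is not an index of $W$. In each symbol, one entry is rapid and the other is tempered. Separating the slice $j=0$ from the rest gives $h(n)=n+\sigma h'(n)$, and \eqref{move} gives $h-h'=s\mu$. By \eqref{shift},
\[ [z]=[s\mu z]\qquad\text{for all }z\in H_q(\Z^d,N_d). \]
Lemma~\ref{summation}, applied to $Z_d$, now shows that $H_q(G,N)=0$ for $q>0$ and that $H_0(G,N)\to V\hot W$ is injective.

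For general $W$, a cycle representing a class in $H_q(\Z^d,N_d)$ involves only finitely many $x\in\cS(\Z^d,W)$. By Lemma~\ref{coordinates}, they lie in $\cS(\Z^d,U)$ for a standard space $U$ injecting into $W$. Since $Y$ is flat, $Y\otimes_R\cS(\Z^d,U)$ injects into $N_d$, so the class comes from the corresponding group for $U$. Since $V\hot U\to V\hot W$ is injective, both conclusions carry over to $W$. Finally, $H_0(G,N)\to V\hot W$ is surjective by Lemma~\ref{nuclear}.
\end{proof}

\begin{cor}\label{matrices}
For nuclear Fr\'echet spaces $V$ and $W$, matrix multiplication is a quasi-isomorphism $\cK_G(V)\Lot_F\cK_G(W)\to\cK_G(V\hot W)$.
\end{cor}
\begin{proof}
As a one-sided module, $\cK_G(V)$ is the union over $d$ of the modules $\cS(G,\cS(\Z^d,V))$. Apply Proposition~\ref{tensor} to $\cS(\Z^d,V)$ and $\cS(\Z^d,W)$, and pass to the limit.
\end{proof}

\subsection{Traces}

The next computation is where the difference between $\Q$ and $\C$ disappears. The use of digit expansions to resolve the real numbers is borrowed from Clausen and Scholze \cite{Scholze}.

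\begin{propn}\label{trace}
For any Fr\'echet space $V$, the trace identifies $H_0(F,\cK_G(V))$ with $V$, and $H_q(F,\cK_G(V))=0$ for $q>0$.
\end{propn}
\begin{proof}
Put $M=\cK_G(V)$. As for any crossed product, $H_*(F,M)$ is the hyperhomology of $G$ with coefficients in $C_*(R,M)$, on which $G$ acts by conjugation. Write $M=Y\oplus M'$, where $Y=\cS(G,V)$ consists of the diagonal matrices and $M'$ of the matrices with zero diagonal. This is a $G$-equivariant decomposition of $R$-bimodules.

We claim that $H_*(R,M')=0$. Fix $d$, choose an injection $\nu:\Z^d\to\{1,2,\ldots\}$ of polynomial growth, and let $\phi\in R$ equal $1/\nu$ on $\Z^d$. For distinct $g,g'\in\Z^d$, we have $|\phi(g)-\phi(g')|\geq1/(\nu(g)\nu(g'))$. So $m\mapsto\phi m-m\phi$ is an automorphism of the bimodule $M'_d$. It induces zero on Hochschild homology, because $\phi$ is central in $R$. This proves the claim.

Let $D\subseteq R$ consist of the functions that take finitely many values, all in $\Q(i)$. It is a directed union of finite products of copies of $\Q(i)$, which are separable $\Q$-algebras. In particular, every $D$-module is flat. Also, $C_*(R,Y)$ maps quasi-isomorphically and equivariantly onto the normalized Hochschild complex over $D$ (\cite{Loday}, 1.2.13). The terms of the latter are $Y\otimes_D\bar R^{\otimes_Dq}$, where $\bar R=R/D$. In view of Lemma~\ref{summation}, it suffices to prove that
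\begin{equation}\label{acyclic}
H_*\big(G,Y\otimes_D\bar R^{\otimes_Dq}\big)=0\qquad\text{for }q\geq1.
\end{equation}

Let $\cB$ be the $D$-module of functions $a:G\times\N\to\Q(i)$ taking finitely many values. Put $(\theta a)(g,k)=\frac12a(g,k+1)$ and $c(a)(g)=\sum_k2^{-k}a(g,k)$. We check that the $G$-equivariant sequence
\begin{equation}\label{digits}
0\to\cB\xrightarrow{\,1-\theta\,}\cB\xrightarrow{\ c\ }\bar R\to0
\end{equation}
is exact. It is a complex, since $c((1-\theta)a)=a(\cdot,0)\in D$. The first map is injective because elements of $\cB$ are bounded, and the second is surjective by binary expansion. Suppose that $c(a)\in D$, and put $b(g,k)=\sum_l2^{-l}a(g,k+l)$. Then $b(\cdot,0)\in D$ and $b(g,k+1)=2b(g,k)-2a(g,k)$. So the values of $b$ lie in $\Q(i)$ and have a common denominator. They are also bounded, so $b\in\cB$. Finally, $(1-\theta)b=a$.

Put $N=Y\otimes_D\cB\otimes_D\bar R^{\otimes_D(q-1)}$. By \eqref{digits}, the assertion \eqref{acyclic} says that $1-\theta$ is bijective on $H_*(G,N)$. We construct its inverse as a Neumann series stored along a new coordinate. Define $\gamma:N_d\to N_{d+1}$ by
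\[ \gamma(y\otimes a\otimes r_2\otimes\cdots\otimes r_q)=\tilde y\otimes\tilde a\otimes\tilde r_2\otimes\cdots\otimes\tilde r_q, \]
where, for $g\in\Z^d$ and $j\geq0$,
\[ \tilde y(g,j)=2^{-j}y(g),\qquad\tilde a((g,j),k)=a(g,k+j),\qquad\tilde r(g,j)=r(g), \]
and these functions vanish elsewhere. The map $r\mapsto\tilde r$ preserves $D$, so $\gamma$ is well defined. It is $\Z^d$-equivariant and commutes with $\theta$. Separating the slice $j=0$ from the rest gives $\gamma(n)=n+\sigma\gamma(\theta n)$. By \eqref{shift}, every $z\in H_*(\Z^d,N_d)$ satisfies
\[ [z]=[\gamma(1-\theta)z]=(1-\theta)[\gamma z]. \]
This shows that $1-\theta$ is surjective on $H_*(G,N)$. If $(1-\theta)[z]=0$, then after increasing $d$ we have $(1-\theta)z=0$ in $H_*(\Z^d,N_d)$, so $[z]=0$. Thus $1-\theta$ is injective as well.
\end{proof}

\section{K-theory of smoothing operators}

In this section we prove the second main result. Let $L$ be a unital, nuclear Fr\'echet algebra and put $A=\cK_G(L)$. As a directed union of H-unital algebras, $A$ is H-unital. For a Fr\'echet $L$-bimodule $N$, let $C^{\cont}_n(L,N)=N\hot L^{\hot n}$ be the continuous Hochschild complex. The \textbf{generalized trace} is the chain map
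\begin{gather*}
\tr:C_n(A,\cK_G(N))\to C_n^{\cont}(L,N),\\
m\otimes a_1\otimes\cdots\otimes a_n\mapsto\sum_{g_0,\ldots,g_n}m(g_0,g_1)\otimes a_1(g_1,g_2)\otimes\cdots\otimes a_n(g_n,g_0).
\end{gather*}

\begin{propn}\label{hochschild}
The generalized trace $C_*(A,A)\to C_*^{\cont}(L,L)$ is a quasi-isomorphism.
\end{propn}
\begin{proof}
First consider a bimodule of the form $N=L\hot V\hot L$, where $V$ is a nuclear Fr\'echet space. The homology of $C_*^{\cont}(L,N)$ is $V\hot L$, concentrated in degree zero, and the identification sends $l\otimes v\otimes l'$ to $v\otimes l'l$. By Corollary~\ref{matrices},
\[ \cK_G(N)\simeq A\Lot_F\cK_G(V)\Lot_FA \]
as $A$-bimodules. Hochschild homology is invariant under cyclic permutation of derived tensor factors. Using this, H-unitality and Corollary~\ref{matrices} in turn, we get
\begin{align*}
H_*(A^+,\cK_G(N))&\cong H_*\big(F,\ \cK_G(V)\Lot_FA\Lot_{A^+}A\big)\\
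&\cong H_*\big(F,\ \cK_G(V)\Lot_FA\big)\\
&\cong H_*\big(F,\ \cK_G(V\hot L)\big).
\end{align*}
By Proposition~\ref{trace}, this is $V\hot L$, concentrated in degree zero. The identification sends the class of $a\otimes m\otimes a'$ to the trace of $ma'a$, so it is the one induced by the generalized trace. Hence the generalized trace is a quasi-isomorphism for $N$.

The continuous bar resolution of $L$ consists of the bimodules $L\hot L^{\hot p}\hot L$, which are of the above form. It has a continuous linear contraction, so it stays exact under both of the functors $C_n(A,\cK_G(-))$ and $C_n^{\cont}(L,-)$. Comparing the two resulting first quadrant double complexes proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Lemma~\ref{stable}, the inclusions $\cK(L)\cong\cK_{\Z}(L)\subseteq\cK_{\Z^2}(L)\subseteq\cdots$ induce isomorphisms on Hochschild homology, and their union is $A$. So Proposition~\ref{hochschild} remains true with $\cK(L)$ in place of $A$.

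The generalized trace commutes with the face maps and the cyclic operators. It therefore defines a map of cyclic bicomplexes. We have just seen that this map is a quasi-isomorphism on the Hochschild columns. The bar columns are acyclic on both sides, because $\cK(L)$ is H-unital and $L$ is unital. Hence $HC_*(\cK(L))\cong HC^{\cont}_*(L)$, and the long exact sequence follows from Theorem~\ref{main1}.
\end{proof}

The same comparison of columns identifies $HC^-(\cK(L))$ and $HP(\cK(L))$ with the corresponding continuous theories of $L$. Theorem~\ref{square} thus takes the following form.

\begin{cor}
For any unital, nuclear Fr\'echet algebra $L$, there is a natural equivalence
\[ K(\cK(L))\simeq\Ktop(L)\times_{HP^{\cont}(L)}HC^{-,\cont}(L). \]
\end{cor}

Finally, we specialize to $L=\C$.

\begin{proof}[Proof of Corollary~\ref{main3}]
For $n\geq0$, the algebra $\cK(S^n\C)$ is dense and closed under holomorphic functional calculus in $C_0((0,1)^n,\mathbb{K})$. By Corollary~\ref{topological} and Bott periodicity, $\Ktop_n(\C)$ is $\Z$ for even $n$ and zero for odd $n$. This settles the degrees $n\leq0$.

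Let $m\geq1$. Since $HC^{\cont}_n(\C)$ is $\C$ for even $n\geq0$ and zero otherwise, Theorem~\ref{main2} gives an exact sequence
\[ 0\to K_{2m}(\cK)\to\Z\xrightarrow{\ \partial\ }\C\to K_{2m-1}(\cK)\to0. \]
By Theorem~\ref{square}, $\partial$ is the composition of $\Ktop_{2m}(\C)\to HP_{2m}(\cK)$ with the map $HP_{2m}(\cK)\to HC_{2m-2}(\cK)$. The second map is an isomorphism, because it is one for the continuous theories of $\C$. The suspension isomorphisms identify the first map with the Chern character
\[ K_0(\cK(S^{2m}\C))\to HP_0(\cK(S^{2m}\C)). \]
This is injective, since the Bott generator pairs nontrivially with the cyclic cocycle
\[ (a_0,\ldots,a_{2m})\mapsto\int_{[0,1]^{2m}}\tr(a_0\,da_1\cdots da_{2m}). \]
Thus $\partial$ is injective, so $K_{2m}(\cK)=0$ and $K_{2m-1}(\cK)\cong\C/\Z$.
\end{proof}

\end{document}
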